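\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{The Etingof--Ostrik conjecture in complexity one.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we prove the finite generation conjecture of Etingof and Ostrik for finite tensor categories of complexity one, in every characteristic. It is enough that infinitely many terms in the minimal projective resolution of the unit have bounded length, or that the lengths grow more slowly than $\sqrt{\log n}$. We show that the resolution is then periodic. More generally, we prove that a non-projective simple module over any self-injective algebra is either periodic or has syzygies whose dimensions tend to infinity, with an explicit estimate.
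\end{abstract}

\medskip

{\it 2020 Mathematics Subject Classification.} Monoidal categories (18M05), Hopf algebras (16T05), syzygies and resolutions (16E05), self-injective rings (16D50).

\section{Introduction}
The cohomology ring of a finite group is finitely generated, by the work of Golod, Venkov and Evens. Friedlander and Suslin extended this to finite group schemes \cite{fs}, and Etingof and Ostrik conjectured that it holds for every finite tensor category \cite{eo}. The conjecture is known for many families, for example small quantum groups \cite{gk} and complex pointed Hopf algebras with abelian group of grouplikes \cite{mpsw, aapw}. Its behavior under duality is studied in \cite{np}, and \cite{bergh} reformulates it in terms of Hochschild cohomology. Here we replace structural assumptions on the category by an assumption on growth. Our main result is Theorem \ref{main}, which settles the conjecture for all categories of complexity one, i.e., those in which the minimal projective resolution of the unit has terms of bounded length. We do not prove the conjecture in higher complexity.

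More precisely, we show that such a resolution is periodic, and finite generation follows. The usual argument runs in the opposite direction. Alperin \cite{alperin} showed by counting that bounded resolutions over group algebras are periodic when the field is algebraic over a finite field, and Eisenbud \cite{eisenbud} removed the restriction on the field by using finite generation of cohomology. For finite tensor categories, Bergh, Plavnik and Witherspoon \cite{bpw1, bpw2} relate complexity, support varieties and periodicity, again assuming finite generation. Some assumption is needed, since self-injective algebras can have modules with bounded non-periodic resolutions \cite{schulz, gp}.

We show in Proposition \ref{dichotomy} that such a module is never simple. As a consequence, a connected non-semisimple self-injective algebra has complexity one if and only if it is twisted periodic (Proposition \ref{twisted}). For trivial extension algebras this equivalence is due to Chan, Darp\"o, Iyama and Marczinzik \cite{cdim}.

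The method is to make Alperin's counting argument work over an arbitrary field, by counting irreducible components of module varieties in place of modules. For this we use Dade's algebraically rigid modules \cite{dade}. The qualitative facts about them in Section \ref{rigidsection} are not claimed as new. The same circle of ideas appears in Rouquier's work on stable equivalences \cite{rouquier}, and in the theorem of Carlson and Nakano that a finite group scheme has finitely many endotrivial modules of each dimension \cite{cn}. We give complete proofs because we need an explicit count. What we add is the resulting dichotomy for the growth of syzygies and its application to finite generation.

Conventions: the field $k$ is algebraically closed and of any characteristic, except in Example \ref{anyfield}. Algebras over $k$ and their modules are finite dimensional, and modules are left modules. Tensor categories are understood as in \cite{EGNO}; no braiding, pivotal structure or fiber functor is assumed. The logarithm is the natural one.

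\section{A review of minimal resolutions}\label{review}
Let $\Lambda$ be a self-injective algebra. Lengths of modules and periodicity are Morita invariant, so we always take $\Lambda$ to be basic. Then the simple modules are one dimensional and length agrees with dimension. We write $$m=\dim\Lambda.$$

For a module $M$ let $P(M)\to M$ be its projective cover and $\Omega M$ the kernel. The following facts can be found in \cite[IV.3]{ars}. The module $\Omega M$ has no non-zero projective summands. If $M$ has none either, then $\Omega M\to P(M)$ is an injective hull, so that $M$ is determined by $\Omega M$. For such an $M$ and for $a<b$ it follows that
\begin{equation}\label{cancel}
\Omega^aM\simeq\Omega^bM\quad\Longrightarrow\quad M\simeq\Omega^{b-a}M.
\end{equation}
We call $M$ periodic if $\Omega^rM\simeq M$ for some $r>0$.

Let $\ell_n(M)$ be the length of $P(\Omega^nM)$, the $n$-th term of the minimal projective resolution of $M$. Then
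\begin{equation}\label{betti}
\dim\Omega^nM\leq\ell_n(M)=\sum_S\dim\Ext^n_\Lambda(M,S)\cdot\dim P(S),
\end{equation}
where $S$ runs over the isomorphism classes of simple modules. A non-projective $M$ has complexity one if the sequence $\ell_n(M)$ is bounded.

Now let $\Cc$ be a finite tensor category with unit $\one$. We use the following from \cite[Sections 4.2, 4.3, 6.1]{EGNO}. The product $\ot$ is exact in both variables, and the product of any object with a projective one is projective. Projective and injective objects coincide. The unit is simple, and it is projective exactly when $\Cc$ is semisimple. In particular, as an abelian category, $\Cc$ is the category of modules over a basic self-injective algebra $\Lambda$, and $\one$ is a simple $\Lambda$-module.

The ring $H^\bullet(\Cc)=\Ext^\bullet_\Cc(\one,\one)$ is graded commutative. A class $\zeta$ acts on $\Ext^\bullet_\Cc(X,Y)$ by the Yoneda product with $\zeta\ot X$.

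\begin{definition}
We say that $\Cc$ is of finite type if $H^\bullet(\Cc)$ is a finitely generated algebra and $\Ext^\bullet_\Cc(X,Y)$ is a finitely generated $H^\bullet(\Cc)$-module for all $X$ and $Y$.
\end{definition}

The conjecture of \cite{eo} is that every finite tensor category is of finite type.

\section{A supply of rigid modules}\label{rigidsection}
Let $R=k[[t]]$ and $\Lambda_R=\Lambda\ot_kR$. A lattice is a $\Lambda_R$-module $\Lc$ that is free of finite rank over $R$. Its reduction is the $\Lambda$-module $\overline{\Lc}=\Lc/t\Lc$. Every module $M$ is the reduction of the constant lattice $M_R=M\ot_kR$. Since $R$ is complete, lattices satisfy the Krull--Schmidt theorem \cite[Theorem 6.12]{cr}, so common direct summands can be cancelled.

\begin{definition}
A module $M$ is rigid if every lattice with reduction isomorphic to $M$ is isomorphic to $M_R$.
\end{definition}

\begin{lemma}\label{simple}
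Simple modules are rigid.
\end{lemma}
\begin{proof}
A lattice with simple reduction has rank one, so it is given by a $k$-algebra homomorphism $\Lambda\to R$. The image is a finite dimensional integral domain over $k$, hence it is $k$. Thus the lattice is constant.
\end{proof}

\begin{remark}
Rigidity of $M$ does not require $\Ext^1_\Lambda(M,M)=0$, and this matters in positive characteristic. If $\Cc$ is not semisimple then $\Ext^1_\Cc(\Omega^n\one,\Omega^n\one)\simeq H^1(\Cc)$. This group vanishes in characteristic zero \cite{eo}, but in characteristic $p$ it is non-zero already for the representations of a non-trivial $p$-group.
\end{remark}

\subsection{The passage to syzygies}
Self-injectivity enters through the first part of the next Lemma.

\begin{lemma}\label{lifting}
Let $\Lc$ and $\Lc'$ be lattices and let $P$ be a projective $\Lambda$-module.
\begin{enumerate}[(a)]
\item Every homomorphism $\overline{\Lc}\to P$ is the reduction of a homomorphism $\Lc\to P_R$.
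\item If $f:\Lc\to\Lc'$ has an injective reduction $\overline{f}$, then $f$ is injective and its cokernel is a lattice whose reduction is the cokernel of $\overline{f}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The module $P$ is injective, so it is a summand of a sum of copies of $\Hom_k(\Lambda,k)$. It is therefore enough to prove (a) for $P=\Hom_k(\Lambda,k)$. Then $P_R=\Hom_R(\Lambda_R,R)$, and evaluation at $1\in\Lambda$ gives identifications $$\Hom_{\Lambda_R}(\Lc,P_R)\simeq\Hom_R(\Lc,R),\qquad\Hom_\Lambda(\overline{\Lc},P)\simeq\Hom_k(\overline{\Lc},k)$$ that are compatible with reduction. The reduction map between the right hand sides is surjective because $\Lc$ is free over $R$.

For (b), write $f$ as a matrix over $R$. It has a minor of size $\operatorname{rank}\Lc$ that is non-zero modulo $t$, hence invertible. So $f$ is a split injection of $R$-modules and its cokernel is free. The last claim holds because reduction is right exact.
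\end{proof}

\begin{proposition}\label{syzygy}
If $M$ is rigid then so is $\Omega M$.
\end{proposition}
\begin{proof}
Let $P=P(M)$ and let $\Nc$ be a lattice with reduction $\Omega M$. By Lemma \ref{lifting} the inclusion $\Omega M\to P$ lifts to an exact sequence of lattices $$0\to\Nc\to P_R\to\Lc\to0$$ with $\overline{\Lc}\simeq M$. Since $M$ is rigid, $\Lc\simeq M_R$. We also have the constant exact sequence $$0\to(\Omega M)_R\to P_R\to M_R\to0.$$ As $P_R$ is projective over $\Lambda_R$, Schanuel's lemma gives $\Nc\oplus P_R\simeq(\Omega M)_R\oplus P_R$. Cancelling $P_R$ we get $\Nc\simeq(\Omega M)_R$.
\end{proof}

\subsection{The number of rigid modules}
Let $\Rep_d$ be the set of unital algebra homomorphisms $\rho:\Lambda\to M_d(k)$. It is a closed subset of the affine space $\Hom_k(\Lambda,M_d(k))$ of dimension $md^2$, defined by equations of degree at most two. The group $GL_d$ acts on it by conjugation, and the orbits correspond to the isomorphism classes of $d$-dimensional modules. Denote the orbit of $M$ by $O_M$.

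\begin{lemma}\label{component}
If $M$ is rigid of dimension $d$, then the closure $\overline{O}_M$ is an irreducible component of $\Rep_d$.
\end{lemma}
\begin{proof}
Since $GL_d$ is irreducible, $\overline{O}_M$ lies in an irreducible component $Z$. Suppose that there is a point $z\in Z$ outside $\overline{O}_M$. Choose a polynomial $f$ that vanishes on $O_M$ but not at $z$, and a point $\rho_0\in O_M$.

Any two points of an irreducible variety lie on an irreducible curve in it \cite[Section 6]{mumford}. Take such a curve in $Z$ through $\rho_0$ and $z$, and complete its normalization at a point over $\rho_0$. This embeds the coordinate ring of the curve into $R$. We obtain an algebra homomorphism $$\rho:\Lambda\to M_d(R)$$ that reduces to $\rho_0$ and satisfies $f(\rho)\neq0$ in $R$.

The homomorphism $\rho$ makes $R^d$ into a lattice with reduction $M$. By rigidity $\rho=g\rho_0g^{-1}$ for some $g\in GL_d(R)$. On the other hand, the regular function $h\mapsto f(h\rho_0h^{-1})$ vanishes on $GL_d(k)$, so it is zero in the coordinate ring of $GL_d$. Evaluating it at $g$ gives $f(\rho)=0$, a contradiction.
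\end{proof}

The next Lemma is a standard form of B\'ezout's inequality.

\begin{lemma}\label{bezout}
A closed subset of $\mathbb{A}^N$ defined by equations of degree at most two has at most $2^N$ irreducible components.
\end{lemma}
\begin{proof}
For a closed subset $V$ let $w(V)=\sum_Z2^{\dim Z}\deg Z$, where $Z$ runs over its irreducible components. Impose one more equation $f=0$ of degree at most two. A component $Z$ on which $f$ vanishes is unchanged. Any other $Z$ is replaced by a possibly empty union of varieties of dimension $\dim Z-1$, whose degrees add up to at most $2\deg Z$ by B\'ezout's theorem. Thus $w$ does not increase. Since $w(\mathbb{A}^N)=2^N$ and every component contributes at least $1$, we are done.
\end{proof}

\begin{proposition}\label{count}
For every integer $d\geq1$ there are fewer than $2^{md^2+1}$ isomorphism classes of non-zero rigid modules of dimension at most $d$.
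\end{proposition}
\begin{proof}
An orbit is open in its closure, so distinct orbits have distinct closures. By Lemmas \ref{component} and \ref{bezout} there are at most $2^{me^2}$ classes of rigid modules of dimension $e$. Finally $\sum_{e=1}^d2^{me^2}<2^{md^2+1}$.
\end{proof}

\section{From slow growth to finite generation}

\subsection{Self-injective algebras}
We can now count syzygies.

\begin{proposition}\label{dichotomy}
Let $S$ be a non-projective simple module over a basic self-injective algebra of dimension $m$. Then either $S$ is periodic, or for every real $d\geq0$ we have
\begin{equation}\label{estimate}
\#\{n\geq0:\ \dim\Omega^nS\leq d\}<2^{md^2+1}.
\end{equation}
In the second case $\ell_n(S)$ tends to infinity, and the set of $n\geq1$ with $\ell_n(S)\leq\sqrt{(\log n)/m}$ has density zero.
\end{proposition}
\begin{proof}
The modules $\Omega^nS$ are non-zero, and they are rigid by Lemma \ref{simple} and Proposition \ref{syzygy}. If $S$ is not periodic then they are pairwise non-isomorphic by \eqref{cancel}. For $d\geq1$ we obtain \eqref{estimate} by applying Proposition \ref{count} to the integer part of $d$. For $d<1$ the set is empty.

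By \eqref{betti} the same estimate holds with $\ell_n(S)$ in place of $\dim\Omega^nS$, so $\ell_n(S)$ tends to infinity. Taking $d=\sqrt{(\log N)/m}$, we see that fewer than $2N^{\log2}$ of the integers $1\leq n\leq N$ satisfy $\ell_n(S)\leq\sqrt{(\log n)/m}$. Since $\log2<1$, their density is zero.
\end{proof}

\begin{remark}
The Proposition concerns one simple module and assumes nothing about the others. Thus in any finite tensor category, whatever the complexity of the unit, a simple object of complexity one is periodic.
\end{remark}

Recall that $\Lambda$ is twisted periodic if some positive syzygy of $\Lambda$ as a bimodule is isomorphic to $\Lambda$ with one of the two actions twisted by an automorphism. Green, Snashall and Solberg proved that a connected non-semisimple algebra over $k$ is twisted periodic if and only if all of its simple modules are periodic \cite[Theorem 1.4]{gss}.

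\begin{proposition}\label{twisted}
For a connected non-semisimple self-injective algebra $\Lambda$ the following are equivalent:
\begin{enumerate}[(a)]
\item for every simple module $S$ the sequence $\ell_n(S)$ has a bounded subsequence;
\item for every module $M$ the sequence $\ell_n(M)$ is bounded;
\item $\Lambda$ is twisted periodic.
\end{enumerate}
\end{proposition}
\begin{proof}
A simple projective module would be injective and would form a block of its own, so there are none. By Proposition \ref{dichotomy}, (a) holds if and only if all simple modules are periodic, and this is (c) by the theorem just quoted. If all simple modules are periodic then (b) follows from the horseshoe lemma, by induction on the length of $M$. Clearly (b) implies (a).
\end{proof}

\subsection{Tensor categories}
In a tensor category the periodicity of the unit alone controls all of the cohomology. This is the familiar argument for groups with periodic cohomology.

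\begin{lemma}\label{periodicunit}
Let $\Cc$ be a finite tensor category with $\Omega^r\one\simeq\one$ for some $r>0$. Then there is a class $\zeta\in H^r(\Cc)$ such that, for all $X$ and $Y$, the map $$\zeta:\Ext^i_\Cc(X,Y)\to\Ext^{i+r}_\Cc(X,Y)$$ is surjective for $i=0$ and bijective for $i>0$. For $i=0$ its kernel consists of the morphisms that factor through a projective object.
\end{lemma}
\begin{proof}
The minimal resolution of the unit gives an exact sequence $$0\to\one\to P_{r-1}\to\cdots\to P_0\to\one\to0$$ with all $P_j$ projective. Let $\zeta$ be its class. Then $\zeta\ot X$ is the class of the exact sequence
\begin{equation}\label{sequence}
0\to X\to P_{r-1}\ot X\to\cdots\to P_0\ot X\to X\to0,
\end{equation}
whose middle terms are again projective.

Break \eqref{sequence} into $r$ short exact sequences. Up to sign, the product with $\zeta\ot X$ is the composition of their connecting homomorphisms for $\Ext^\bullet_\Cc(-,Y)$. Since the middle terms are projective, a connecting homomorphism is bijective when its source is in positive degree, and surjective when its source is in degree zero.

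For $i=0$ the kernel thus consists of the morphisms $X\to Y$ that extend to $P_{r-1}\ot X$. Since projective objects are injective, these are exactly the morphisms that factor through some projective object.
\end{proof}

Putting this together with Proposition \ref{dichotomy} we obtain our main result.

\begin{theorem}\label{main}
Let $\Cc$ be a non-semisimple finite tensor category over an algebraically closed field of any characteristic. Let $m$ be the dimension of its basic algebra and let $\ell_n=\ell_n(\one)$. The following are equivalent:
\begin{enumerate}[(a)]
\item the sequence $\ell_n$ is bounded, i.e., $\Cc$ has complexity one;
\item the sequence $\ell_n$ has a bounded subsequence;
\item the set of $n\geq1$ with $\ell_n\leq\sqrt{(\log n)/m}$ has positive upper density;
\item the unit is periodic;
\item $\Cc$ is of finite type and $H^\bullet(\Cc)$ has Krull dimension one.
\end{enumerate}
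If they hold and $\Omega^r\one\simeq\one$ with $r>0$, then $H^\bullet(\Cc)$ is free of finite rank over a polynomial subalgebra $k[\zeta]$ with $\zeta$ of degree $r$, and every $\Ext^\bullet_\Cc(X,Y)$ is generated over $k[\zeta]$ in degrees less than $r$.
\end{theorem}
\begin{proof}
Clearly (a) implies both (b) and (c). The unit is a non-projective simple module over a basic self-injective algebra, so each of (b) and (c) implies (d) by Proposition \ref{dichotomy}.

Assume (d) and take $\zeta$ from Lemma \ref{periodicunit}. The Lemma shows that $\Ext^\bullet_\Cc(X,Y)$ is generated over $k[\zeta]$ by the finite dimensional space $\bigoplus_{i<r}\Ext^i_\Cc(X,Y)$. The identity of $\one$ spans $H^0(\Cc)$, and it does not factor through a projective object because $\one$ is not projective. Hence multiplication by $\zeta$ is injective on all of $H^\bullet(\Cc)$. So $k[\zeta]$ is a polynomial algebra, and $H^\bullet(\Cc)$ is a finitely generated torsion free graded module over it, hence a free one. This proves (e) and the last assertion.

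Finally assume (e). For a simple $S$, the space $\Ext^\bullet_\Cc(\one,S)$ is a finitely generated graded module over the even part of $H^\bullet(\Cc)$. The latter is a finitely generated connected commutative algebra of Krull dimension one, so $\dim\Ext^n_\Cc(\one,S)$ is bounded in $n$. Now (a) follows from \eqref{betti}.
\end{proof}

\begin{remark}
Under the conditions of the Theorem, every object $X$ without non-zero projective summands satisfies $\Omega^rX\simeq X$, by \eqref{sequence} and Schanuel's lemma. Moreover, Lemma \ref{periodicunit} shows that $\Ext^{jr}_\Cc(X,X)\neq0$ for all $j\geq1$ and all non-projective $X$. Thus Tachikawa's second conjecture holds for these categories. A counterexample to it among general symmetric algebras is given in \cite{openai}.
\end{remark}

\subsection{Some examples}
For Hopf algebras the hypothesis can be checked on any projective resolution, or on a degeneration of the underlying algebra.

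\begin{example}\label{anyfield}
Let $H$ be a finite dimensional Hopf algebra over an arbitrary field $F$. Suppose that the trivial module has a projective resolution in which infinitely many terms have dimension at most $d$. Then $H^\bullet(H,F)$ is finitely generated, and $\Ext^\bullet_H(X,Y)$ is a finitely generated module over it for all finite dimensional $X$ and $Y$.

Indeed, extend scalars to the algebraic closure $\overline{F}$. The minimal resolution is a direct summand of the extended one, so the category of modules over $H\ot_F\overline{F}$ is semisimple or satisfies (b) of Theorem \ref{main}. In either case it is of finite type. The formation of $\Ext$ commutes with extension of scalars. A connected graded algebra, or a non-negatively graded module over it, is finitely generated exactly when its space of indecomposables is finite dimensional, so finite generation descends to $F$.
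\end{example}

\begin{example}
Let $H$ be a Hopf algebra over $k$ with a finite algebra filtration $F_\bullet H$, not necessarily compatible with the coproduct. Filter each simple module $S$ by the subspaces $(F_iH)v$ for some $0\neq v\in S$. The associated graded of the bar complex that computes $\Ext^\bullet_H(k,S)$ is the corresponding bar complex for $\operatorname{gr}H$, so $$\dim\Ext^n_H(k,S)\leq\dim\Ext^n_{\operatorname{gr}H}(\operatorname{gr}k,\operatorname{gr}S).$$ Suppose that $\operatorname{gr}k$ has a projective resolution over $\operatorname{gr}H$ with infinitely many terms of bounded dimension. Then the right hand side is bounded along the same subsequence for every $S$. By \eqref{betti} and Theorem \ref{main}, the category of $H$-modules is of finite type. Here $\operatorname{gr}H$ need not be self-injective, and no permanent cycles in the spectral sequence of the filtration have to be found.
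\end{example}

\section{Appendix}
We end with two examples which show that neither simplicity nor self-injectivity can be dropped from Proposition \ref{dichotomy}. The first one is of the type found by Schulz \cite{schulz}.

\begin{example}\label{quantum}
Suppose that $q\in k^\times$ is not a root of unity, and consider the self-injective algebra $$\Lambda=k\langle x,y\rangle/(x^2,\,y^2,\,xy+qyx).$$ For $c\in k$ let $M_c=\Lambda/\Lambda(x+cy)$. This module has dimension two, and its annihilator meets the span of $x$ and $y$ in the line through $x+cy$. Hence the $M_c$ are pairwise non-isomorphic. From $$(x+ay)(x+cy)=(a-qc)yx$$ we get $\Omega M_c\simeq M_{qc}$. So $M_1$ has a bounded resolution whose syzygies never repeat. It is not rigid, as one sees by taking $c=1+t$.
\end{example}

\begin{example}
With $\Lambda$ and $M_1$ as in Example \ref{quantum}, let $$\Gamma=\begin{pmatrix}\Lambda&M_1\\0&k\end{pmatrix}$$ and let $S$ be the simple $\Gamma$-module at the second vertex. Then $\Omega S\simeq M_1$, and projective $\Lambda$-modules remain projective over $\Gamma$. Thus $\Omega^{n+1}S\simeq M_{q^n}$ for all $n\geq0$. The module $S$ is simple and has a bounded resolution, but its syzygies never repeat. In particular Proposition \ref{syzygy} fails for $\Gamma$.
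\end{example}

\end{document}
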